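\documentclass[10pt]{amsart}
\usepackage{latexsym,amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\la}{\lambda}
\newcommand{\e}{\varepsilon}
\newcommand{\R}{{\mathbb R}}
\newcommand{\p}{\partial}

\begin{document}

\title[Quasilinear wave equations in high dimensions]
{Rough solutions of quasilinear wave equations in dimensions six and higher}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that quasilinear wave equations on $\R^{1+n}$, $n\ge6$, are locally
well-posed in $H^s\times H^{s-1}$ for every $s>\tfrac{n+1}2$. Smith and Tataru
\cite{ST} reached this exponent for $n=3,4,5$, while in higher dimensions
Tataru's theorem \cite{T3} requires $s>\tfrac{n+1}2+\tfrac16$. The result comes
from a linear $L^2_tL^\infty_x$ estimate, with an arbitrarily small loss, for
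metrics which need not solve any equation. It therefore also covers systems with
several wave speeds. We prove this estimate by iterating the weak-type argument
of Bourgain \cite{B}, in the form used by Sogge \cite{S} for eigenfunctions,
along a tree of wave packets.
\end{abstract}

\maketitle

\section{Introduction}

Let $x_0=t$, $\p=(\p_0,\dots,\p_n)$, and let $u=(u^1,\dots,u^N)$ be real valued.
We consider the Cauchy problem
\begin{equation}\label{eq}
g_J^{ij}(u)\,\p_i\p_ju^J=q_J(u)(\p u,\p u),\quad 1\le J\le N,
\qquad (u,\p_tu)|_{t=0}=(u_0,u_1).
\end{equation}
The symmetric matrices $g_J$ and the quadratic forms $q_J$ depend smoothly on
$u\in\R^N$. We assume that $g_J^{00}=-1$ and that $(g_J^{jk})_{1\le j,k\le n}$
is positive definite. The usual quasilinear wave equation is the case $N=1$.

The problem is to decide for which $s$ one can solve \eqref{eq} with data in
$H^s\times H^{s-1}$. Energy estimates hold as long as $\p u\in L^2_tL^\infty_x$,
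and with the Sobolev embedding they give $s>\tfrac n2+1$; see \cite{HKM}. For the
flat wave equation with $n\ge3$, dispersion yields $\p u\in L^2_tL^\infty_x$ as
soon as
\begin{equation}\label{range}
s>\tfrac{n+1}2 .
\end{equation}
The difficulty in reaching \eqref{range} for \eqref{eq} is that the metric is
then barely Lipschitz. Bahouri and Chemin \cite{BC} and Tataru \cite{T1} treated
$s>\tfrac{n+1}2+\tfrac14$, and Tataru \cite{T3} lowered this to
$s>\tfrac{n+1}2+\tfrac16$. These results rest on Strichartz estimates with a loss
of derivatives, and the examples in \cite{ST0} show that the loss in \cite{T3}
cannot be reduced for general metrics and sharp admissible exponents.

Further progress has used the fact that the metric solves a wave equation
associated with itself, which makes its null hypersurfaces smoother than
expected. Klainerman and Rodnianski \cite{KR} improved the exponent in this way
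for $n=3$. Smith and Tataru \cite{ST} then obtained \eqref{range} for $n=3,4,5$,
and Wang \cite{QW} gave a geometric proof for $n=3$. In that dimension
\eqref{range} is optimal, by Lindblad's examples \cite{L}. Less regularity
suffices for some equations with special structure, such as the minimal surface
equation \cite{AIT}. For general equations with $n\ge6$, however, the best
result known to us is still that of \cite{T3}.

We show that \eqref{range} suffices in all of the remaining dimensions.

\begin{theorem}\label{thm1}
Let $n\ge6$ and $s>\tfrac{n+1}2$. For every $R>0$ there is a $T>0$ such that, if
$\|u_0\|_{H^s}+\|u_1\|_{H^{s-1}}\le R$, then \eqref{eq} has a unique solution with
\begin{equation}\label{class}
u\in C([0,T];H^s)\cap C^1([0,T];H^{s-1}),\qquad \p u\in L^2([0,T];L^\infty).
\end{equation}
On this ball of data, the map $(u_0,u_1)\mapsto(u,\p_tu)$ is continuous into
$C([0,T];H^s\times H^{s-1})$, and it is Lipschitz for the $H^1\times L^2$ norm.
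\end{theorem}

The metrics $g_J$ may be different, in which case the structure used in
\cite{KR} and \cite{ST} is absent. We do not need it, because
Theorem~\ref{thm1} is a consequence of a purely linear estimate. Write
$\Box_g=g^{ij}\p_i\p_j$, and let $P_\la$, $\la=1,2,4,\dots$, be the
Littlewood-Paley operators in $x$.

\begin{theorem}\label{thm2}
Let $n\ge6$ and $T\le1$. Let $g$ be a symmetric matrix on $[0,T]\times\R^n$ with
$g^{00}=-1$ and $(g^{jk})_{1\le j,k\le n}\ge c>0$. Suppose that, for some
constant matrix $g_\infty$,
\begin{equation}\label{hypg}
g-g_\infty\in L^\infty_tH^{\frac{n+1}2}_x,\qquad \p g\in L^1_tL^\infty_x .
\end{equation}
Then for every $\e>0$
\begin{equation}\label{str}
\|P_\la\p w\|_{L^2_tL^\infty_x}\le C\la^{\frac{n-1}2+\e}
\bigl(\|\p w\|_{L^\infty_tL^2_x}+\|\Box_gw\|_{L^1_tL^2_x}\bigr),
\end{equation}
where $C$ depends only on $n,\e,c$ and on bounds for $g_\infty$ and the norms in
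\eqref{hypg}.
\end{theorem}

By scaling, the exponent $\tfrac{n-1}2$ cannot be lowered even when $g$ is
constant. Most of our work goes into the following first order version of
\eqref{str}. Fix a real $\varphi_0\in C_0^\infty((\tfrac1{40},40))$ which equals
one on $[\tfrac1{20},20]$.

\begin{proposition}\label{prop}
Let $n\ge6$. Let $a(t,x,\xi)$ be real, measurable in $t\in\R$, and smooth and
homogeneous of degree one in $\xi\ne0$. Suppose that, for one choice of sign,
$\pm\p_\xi^2a\ge c>0$ on $\xi^\perp$ when $|\xi|=1$. Suppose also that, for some
smooth homogeneous $a_\infty(\xi)$,
\begin{equation}\label{hypa}
\sup_{t\in\R,\ |\xi|=1}\|\p_\xi^\beta(a-a_\infty)(t,\cdot,\xi)\|_{H^{\frac{n+1}2}}
\le C_\beta\quad\text{for all }\beta .
\end{equation}
Let $A(t)$ be the Weyl quantization of $a\,\varphi_0(|\xi|/\la)$, and let
$S(t,t')$ be the unitary propagator of $i\p_tv=A(t)v$. Then, for
$\varphi\in C_0^\infty((\tfrac14,4))$, $\e>0$ and $\la\ge1$,
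\begin{equation}\label{half}
\|\varphi(|D|/\la)S(t,0)f\|_{L^2([0,1];L^\infty)}\le C\la^{\frac{n-1}2+\e}\|f\|_2 .
\end{equation}
The constant is uniform when $c,a_\infty,C_\beta,\varphi$ and $\e$ are fixed.
\end{proposition}

Let us explain where \eqref{half} comes from. In \cite{S}, following \cite{B}, a
$TT^*$ sum is cut at the distance $r=\la^{-1}\theta^{-2}$ over which a packet of
frequency $\la$ and aperture $\theta$ stays focused. Nearby terms are handled by
an $L^2$ bound and distant ones by a pointwise kernel bound. The Knapp-type
concentration which defeats this scheme is excluded by a separate estimate. We
make the same cut for each aperture in a geometric sequence.

For us the dangerous packets are those which the metric refocuses. Such packets
do exist, but \eqref{hypa} and Chebyshev's inequality show that they are rare.
Among the roughly $\theta^{1-n}$ packets of aperture $\theta$ leaving a point,
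only about $\tau\theta^{-3}$ are newly exposed to refocusing before time $\tau$.
Each contributes $\theta^{n-3}$ to the square of the constant in \eqref{half} on
an interval of length $\tau$. There are $\tau^{-1}$ such intervals, so the total
is $\theta^{n-6}$.

Several other ingredients have a history. Counting the wave packets through two
points is the route to the dispersive estimate in \cite{ST}. Koch, Smith and
Tataru \cite{KST} used almost orthogonality of bushes of packets to obtain
spectral cluster bounds without loss for Lipschitz metrics and large exponents.
Cutting time into frequency dependent intervals goes back to \cite{BC} and
\cite{T1}. Discarding the few trajectories on which a maximal function is large
is familiar from the theory of Sobolev vector fields \cite{CD}.

In \S2 we present the $TT^*$ argument, illustrate it in the flat case, and record
two standard lemmas. Proposition~\ref{prop} is proved in \S3 and the two theorems
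in \S4. The last section lists some questions which remain open. We write
$X\lesssim Y$ if $X\le CY$ with $C$ independent of $\la$, and we call a quantity
\emph{negligible} if it is $O(\la^{-M})$ for every $M$.

\section{The model argument}

Consider a set of points $P=(t_P,x_P)$ whose times $t_P\in[0,1]$ are
$\la^{-1}$-separated. Given functions $\Phi_P\in L^2(\R^n)$ and an interval $J$,
define $\Phi_J:\ell^2\to L^2$ by $\Phi_Jc=\sum_{t_P\in J}c_P\Phi_P$, and put
$$N(\Phi,r)=\sup_{|J|\le r}\|\Phi_J\|^2 .$$
Then $N(\cdot,r)^{1/2}$ is a seminorm. By the Cauchy-Schwarz inequality, if
$\la^{-1}\le r\le r'$,
\begin{equation}\label{triv}
N(\Phi,r)\lesssim\la r\,\sup_P\|\Phi_P\|_2^2,\qquad
N(\Phi,r')\lesssim\tfrac{r'}r\,N(\Phi,r).
\end{equation}

Let $\sigma(D)$ be a Fourier multiplier with real symbol in $C_0^\infty$, and take
\begin{equation}\label{Phi}
\Phi_P=\la^{-\frac n2}S(0,t_P)\,\sigma(D)\delta_{x_P}.
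\end{equation}
By duality, $\sum_P|\sigma(D)S(t_P,0)f(x_P)|^2\le\la^nN(\Phi,1)\|f\|_2^2$. Choose
the times in $t+\la^{-1}{\mathbb Z}$, maximize in each $x_P$, and integrate over
$0\le t\le\la^{-1}$. This gives
\begin{equation}\label{red}
\|\sigma(D)S(t,0)f\|_{L^2([0,1];L^\infty)}^2\le\la^{n-1}\sup N(\Phi,1)\,\|f\|_2^2,
\end{equation}
where the supremum is over all sets of points as above.

The next lemma is our version of the decomposition in \cite{B} and \cite[\S2]{S}.
It allows the kernel bound to hold only after an error has been removed.

\begin{lemma}\label{nearfar}
Let $\la^{-1}\le r\le r'$ and $C_0\ge1$. Suppose that whenever $J,J'$ are
intervals of length $r$, at distance at least $C_0r$ and contained in an interval
of length $r'+r$, there are a unitary operator $U$ and functions $V_P$ such that
$$\|U\Phi_P-V_P\|_2\le\eta\quad(t_P\in J\cup J'),\qquad
|\langle V_P,V_Q\rangle|\le\zeta\quad(t_P\in J,\ t_Q\in J').$$
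Then
$$N(\Phi,r')\lesssim C_0N(\Phi,r)+\la r'\zeta+(r'/r)^2\la r\eta^2 .$$
\end{lemma}

\begin{proof}
Tile an interval of length $r'$ by $O(r'/r)$ intervals of length $r$, and
consider the block matrix $(\Phi_{J'}^*\Phi_J)$. Each row has $O(C_0)$ blocks
for which $J$ and $J'$ are within $C_0r$ of each other, and these have norm at
most $N(\Phi,r)$. For any other block, write $U\Phi_P=V_P+E_P$. Then
$\|E_J\|^2,\|E_{J'}\|^2\lesssim\la r\eta^2$ and
$\|V_{J'}^*V_J\|\lesssim\la r\zeta$. Hence
$$\|\Phi_{J'}^*\Phi_J\|\lesssim\la r\zeta+N(\Phi,r)^{\frac12}(\la r)^{\frac12}\eta
+\la r\eta^2 .$$
Now apply Schur's test, and use $2XY\le X^2+Y^2$ on the middle term.
\end{proof}

As a model, take $a=|\xi|$ and $\sigma=\varphi(|\xi|/\la)$. Stationary phase
gives $|\langle\Phi_P,\Phi_Q\rangle|\lesssim(\la|t_P-t_Q|)^{-\frac{n-1}2}$. If
$n\ge3$ and $K=\la^{1/m}$, the lemma with $\eta=0$ shows that
$N(\Phi,Kr)\lesssim N(\Phi,r)+K$. After $m$ steps we have
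$N(\Phi,1)\le C^mK$, which is \eqref{half} for $m$ large. Note that a power of
$K$ may be \emph{added} at each step, provided that $N(\Phi,r)$ is only
\emph{multiplied} by a constant. We shall respect this distinction in \S3.

We need two more tools. The first is a form of Bernstein's inequality.

\begin{lemma}\label{balls}
Let $f$ be a function on $\R^n$, with values in a Banach space, whose Fourier
transform is supported in a ball of radius $O(\mu)$. Let $B_i$ be balls with a
common radius $\gtrsim\mu^{-1}$, no point lying in more than $M$ of them. Then
$\sum_i\sup_{B_i}|f|^2\lesssim M\mu^n\|f\|_2^2$.
\end{lemma}

\begin{proof}
We have $|f(x)|^2\lesssim\int\mu^n(1+\mu|x-z|)^{-2n}|f(z)|^2dz$, and only
$O(M(1+R)^n)$ of the balls meet $B(z,R/\mu)$.
\end{proof}

The second is the propagation of wave packets; compare
\cite[Proposition 4.3]{KT}. We say that $f$ is \emph{concentrated} in
$X\times\Xi$ if the $L^2$ norms of $f$ outside $X$ and of $\hat f$ outside $\Xi$
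are negligible. Let $L$ be a fixed positive power of $\la$. Given $\ell>0$, to
\emph{enlarge} a set will mean to take its $L\ell$-neighborhood in $x$ and its
$L/\ell$-neighborhood in $\xi$.

\begin{lemma}\label{packets}
Let $b(t,x,\xi)$ be real, and let $I$ be an interval such that
\begin{equation}\label{S2}
\int_I\ell^{|\alpha|-|\beta|}\sup_{x,\xi}|\p_x^\alpha\p_\xi^\beta b|\,dt\lesssim1,
\qquad|\alpha|+|\beta|\ge2 .
\end{equation}
Let $i\p_tv=b^w(t,x,D)v$ and $\|v\|_2\lesssim1$. Suppose that $v$ is initially
concentrated in $X\times\Xi$, where $\ell^{\pm1}$ and the diameters of $X$ and
$\Xi$ are bounded by a power of $\la$. Enlarge $X\times\Xi$, transport it by the
Hamilton flow of $b$ to time $t\in I$, take the product of its two projections,
and enlarge again. Then $v(t)$ is concentrated in the resulting set.
\end{lemma}

\begin{proof}
Rescale so that $\ell=1$, and write the initial value as a superposition of
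coherent states. Those centered outside the first enlargement make a negligible
contribution. It is therefore enough to show that a coherent state centered at
$z(0)$ remains in a bounded subset of ${\mathcal S}$ after translation in phase
space by $-z(t)$, where $z(t)$ is the Hamilton trajectory.

Up to a scalar phase, the translated function $\tilde v$ solves the equation with
symbol
$$\tilde b(t,z)=b(t,z(t)+z)-b(t,z(t))-z\cdot\nabla b(t,z(t)).$$
Let $Z=(x,D)$. Since $\nabla\tilde b(t,0)=0$, each commutator $[\tilde b^w,Z_j]$
has the form $c_0^w+\sum c_i^wZ_i$. By \eqref{S2}, the supremum of every
derivative of the $c_i$ has bounded integral in $t$. The Calder\'on-Vaillancourt
theorem and Gronwall's inequality then bound $\|Z^\gamma\tilde v\|_2$ for all
$\gamma$, by induction on $|\gamma|$.
\end{proof}

\section{Proof of the half-wave estimate}

After a complex conjugation we may assume that the Hessian of $a$ is positive on
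$\xi^\perp$. Fix an integer $m\ge10$, let $\la$ be large, and put
\begin{gather*}
K=\la^{\frac1{2m}},\qquad L=K^{\frac1{10nm}},\qquad\kappa=K^{-4},\\
\theta_k=K^{-k},\qquad r_k=\la^{-1}\theta_k^{-2},\qquad
w_k=\theta_kr_k=(\la\theta_k)^{-1}.
\end{gather*}
Thus $r_{k+1}=K^2r_k$ and $r_{m-4}=\kappa^2$. Implicit constants may depend on
$m$, but \emph{the exponent in a factor $K^C$ will depend only on $n$}.

We may take $\varphi$ real. Split $\varphi(|\xi|/\la)$ into $O(K^{3(n-1)})$ smooth
pieces $\sigma(\xi)$ of aperture $\theta_3$. By \eqref{red}, and since $m$ is
arbitrary, it suffices to show that the family \eqref{Phi} satisfies
\begin{equation}\label{goal}
N(\Phi,1)\lesssim K^C .
\end{equation}
After a rotation, $\sigma$ is supported where $\xi_n>0$ and the \emph{slope}
$y=\xi'/\xi_n\in\R^{n-1}$ is $O(\theta_3)$.

For a homogeneous symbol $b$ we write
$|b|_\beta=\sup_{|\xi|=1}|\p_\xi^\beta b|$ and $\|b\|_\beta=\sup_x|b|_\beta$.
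Bounds involving $\beta$ are asserted for every $\beta$. Let $a_{<\mu}$ be a
smooth truncation of $a$ to frequencies $\lesssim\mu$ in $x$. By \eqref{hypa} and
the Sobolev embedding on the sphere, the part of $a$ at frequency $\mu\ge1$ has
$|\cdot|_\beta$ of size $O(\mu^{-\frac{n+1}2})$ in $L^2_x$. Consequently
\begin{equation}\label{sup}
\|a-a_{<\mu}\|_\beta\lesssim\mu^{-\frac12},\qquad
\|\p_x^\alpha a_{<\mu}\|_\beta\lesssim\mu^{|\alpha|-\frac12}\quad(|\alpha|\ge1).
\end{equation}
If the balls $B_i$ have radius comparable to $\mu^{-1}$ and overlap $O(K^C)$, then
Lemma~\ref{balls}, summed over dyadic frequencies in the first case, gives
\begin{equation}\label{l2}
\sum_i\sup_{B_i}|a-a_{<\mu}|_\beta^2\lesssim\frac{K^C}\mu,\qquad
\sum_i\sup_{B_i}|\p_x^\alpha(a_{<\mu}-a_{<\mu/K})|_\beta^2
\lesssim K^C\mu^{2|\alpha|-1}.
\end{equation}

\subsection{Rays}
Fix $P$. We measure time by the \emph{age} $\rho=t-t_P+r_2$, which will range
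over $[r_2,\kappa^2]$. Call a homogeneous symbol $b$ \emph{regular} on an
interval of ages if
\begin{equation}\label{reg}
\|b-a\|_\beta\lesssim\kappa,\qquad
\int\bigl(\|\p_xb\|_\beta+\rho\|\p_x^2b\|_\beta\bigr)\,d\rho\lesssim\kappa .
\end{equation}
Its \emph{rays} are the solutions of
$$\dot x=\p_\xi b,\qquad\dot y=-\p_{x'}b+y\,\p_{x_n}b,$$
with the right sides evaluated at $\xi=(y,1)$. These are Hamilton's equations
written in terms of the slope. Along a ray, $y$ and $\log\xi_n$ change by
$O(\kappa)$. All slopes that occur below are $o(1)$, and at such slopes
$\p_{\xi'}^2b$ is uniformly positive definite.

\begin{lemma}\label{rays}
Let $b$ be regular on $[\rho_0,\rho_1]$, let $(\delta x,\delta y)$ be the
difference of two of its rays, and put
$\Delta=|\delta x(\rho_0)|/\rho_0+|\delta y(\rho_0)|$.
\begin{enumerate}
\item[(i)] We have $|\delta y(\rho)-\delta y(\rho_0)|\lesssim\kappa\Delta$ and
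$$|\delta x(\rho)|\lesssim|\delta x(\rho_0)|
+(|\delta y(\rho_0)|+\kappa\Delta)(\rho-\rho_0).$$
\item[(ii)] If $\delta x(\rho_0)=0$, then
$|\delta x(\rho)|\approx(\rho-\rho_0)|\delta y(\rho_0)|$.
\item[(iii)] If $\tilde b$ is also regular and
$\int(\rho^{-1}\|\tilde b-b\|_\beta+\|\p_x(\tilde b-b)\|_\beta)\,d\rho\lesssim\theta$,
then rays of $b$ and $\tilde b$ with the same initial point differ by
$O(\theta\rho)$ in $x$ and by $O(\theta)$ in $y$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $|\delta\dot x|\lesssim G_1|\delta x|+|\delta y|$ and
$|\delta\dot y|\lesssim G_2|\delta x|+G_1|\delta y|$, where
$\int(G_1+\rho G_2)\,d\rho\lesssim\kappa$. Let $Y=\sup|\delta y|$. Gronwall's
inequality gives $|\delta x(\rho)|\lesssim|\delta x(\rho_0)|+Y(\rho-\rho_0)$, and
therefore $|\delta y(\rho)-\delta y(\rho_0)|\lesssim\kappa(\Delta+Y)$. Thus
$Y\lesssim\Delta$, and (i) follows. In case (ii) this shows that
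$$\delta x'(\rho)=\int_{\rho_0}^\rho H\,d\rho'\;\delta y(\rho_0)
+O\bigl(\kappa(\rho-\rho_0)|\delta y(\rho_0)|\bigr),$$
where $H$ is an average of the positive definite matrices $\p_{\xi'}^2b$. This
gives the lower bound. For (iii), repeat the proof of (i) with forcing terms,
whose integrals are $O(\theta\rho)$ in the $x$ equation and $O(\theta)$ in the
$y$ equation.
\end{proof}

\subsection{The tree of packets}
We now attach a tree to $P$. A node $T$ of level $k\ge3$ is born at age
$r_{k-1}$. It carries a function $f_T$, a central ray $(x_T,y_T)$, a
\emph{horizon} $h(T)\ge r_{k-1}$, and a symbol $a_T$ defined for
$r_{k-1}\le\rho\le h(T)$. At level $k$ the coefficients are resolved up to the
frequency
$$\mu_k(\rho)=K^{k-3}/\rho=(K^3\theta_k\rho)^{-1}.$$
We write $B_T=B_T(\rho)$ for the ball with center $x_T(\rho)$ and radius
$2/\mu_k(\rho)$.

The root is the only node of level $3$. For it we take
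$f_T=\la^{-n/2}\sigma(D)\delta_{x_P}$, $a_T=a_{<\mu_3}$ and $h(T)=r_{m-4}$. Its
central ray is the ray of $a_T$ which starts from $(x_P,0)$ at age $r_2$.

Next let $T$ be a node of level $k\ge4$ with parent $T^-$. Its function $f_T$ and
its initial slope $y$ are specified below. Its central ray is the ray of
$a_{T^-}$ which starts from $(x_{T^-}(r_{k-1}),y)$ at age $r_{k-1}$, and it is
defined up to age $h(T^-)$. Put $a_k=a_{<\mu_k}-a_{<\mu_{k-1}}$ and
$$M_T(\rho)=\sum_{\alpha,\beta}c_{\alpha\beta}\,\mu_k^{-|\alpha|}
\sup_{B_T}|\p_x^\alpha a_k|_\beta .$$
The $c_{\alpha\beta}>0$ are fixed, and decay so fast that the constants in the
second bound of \eqref{l2} can be summed against them. The horizon of $T$ is the
largest $h(T)\le h(T^-)$ such that
\begin{equation}\label{hor}
\int_{r_{k-1}}^{h(T)}\rho\,\mu_k^2\,M_T\,d\rho\le\kappa .
\end{equation}
Fix $\chi\in C_0^\infty(B(0,2))$ with $\chi=1$ on $B(0,1)$, and set
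$$a_T=a_{T^-}+\chi\bigl(\mu_k(x-x_T)\bigr)\,a_k .$$

By \eqref{sup} for the root and \eqref{hor} for the other ancestors of $T$, the
symbol $a_T$ is regular on $[r_{k-1},h(T)]$. Moreover
\begin{equation}\label{high}
\int_{r_{k-1}}^{h(T)}\rho\,\mu_k^{2-|\alpha|}\|\p_x^\alpha a_T\|_\beta\,d\rho
\lesssim\kappa,\qquad|\alpha|\ge2 .
\end{equation}
Since $\rho\mu_k=K^{k-3}$, \eqref{hor} also shows that $a_T$ and $a_{T^-}$
satisfy the hypothesis of Lemma~\ref{rays}(iii) with $\theta=\theta_k$.

The initial slope of a child $T'$ of $T$ will be within $O(L\theta_k)$ of
$y_T(r_k)$. By Lemma~\ref{rays}(i) and (iii), therefore,
\begin{equation}\label{close}
|x_{T'}-x_T|\lesssim L\theta_k\rho,\qquad|y_{T'}-y_T|\lesssim L\theta_k,
\qquad r_k\le\rho\le h(T).
\end{equation}
Summing a geometric series, we get the same bounds for every descendant $T'$ of
$T$. As $L\theta_k\rho\ll1/\mu_k$, all the cutoffs entering $a_T$ equal one near
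$x_T$. More precisely,
\begin{equation}\label{agree}
a_T=a_{<\mu_k}\quad\text{when}\quad|x-x_T|\le1/\mu_k .
\end{equation}

The \emph{class} of $T$ is the largest $j\le m-4$ with $r_j\le h(T)$. Thus
$j\ge k-1$. We call $T$ \emph{active} if $j\ge k+2$. Only active nodes will have
children, so there are fewer than $m$ levels.

It remains to construct the functions. We shall arrange that
\begin{equation}\label{birth}
\begin{gathered}
f_T\ \text{is concentrated where}\quad|x-x_T(r_{k-1})|\le2Lw_k,\quad
|y-y_T(r_{k-1})|\lesssim\theta_k,\\
\|f_T\|_2^2\lesssim L^{nk}\theta_k^{n-1}\le K\theta_k^{n-1}.
\end{gathered}
\end{equation}
This is clear for the root. The range of $\xi_n/\la$ starts inside
$[\frac15,5]$ and widens by a factor $1+o(1)$ in each generation. It thus stays
inside $[\frac18,8]$, and we do not display it.

Let $T$ be active, of level $k$, and satisfy \eqref{birth}. Let $A_T$ be the Weyl
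quantization of $a_T\varphi_0(|\xi|/\la)$, and solve $i\p_\rho v_T=A_Tv_T$ with
$v_T(r_{k-1})=f_T$. We claim that, for $r_{k-1}\le\rho\le2r_{k+1}$,
\begin{equation}\label{life}
v_T(\rho)\ \text{is concentrated where}\quad
|x-x_T|\lesssim L\theta_k\max(\rho,r_k),\quad|y-y_T|\lesssim L\theta_k .
\end{equation}

To see this, let $\rho'=\max(\rho,r_k)$ and $\ell=(\rho'/\la)^{1/2}$. Then
$w_k\le\ell\le\theta_k\rho'$. Also $\ell\lesssim w_{k+1}=1/\mu_k(r_{k-1})$, so
that $\ell\mu_k\lesssim1$ at all ages under consideration. We check \eqref{S2} on
$[r_{k-1},\rho]$. For $\alpha=0$ it follows from $(\la\ell)^2=\la\rho'\ge1$, and
for $|\alpha|=1$ from \eqref{reg}. For $|\alpha|\ge2$, \eqref{high} bounds the
integral by a multiple of $\la\ell^2\kappa/r_{k-1}\le2K^4\kappa=2$. So
Lemma~\ref{packets} applies. The rays of $a_T$ issuing from the enlarged initial
set differ from the one through $(x_T,y_T)(r_{k-1})$ by $O(L\ell)$ in $x$ and
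$O(L\theta_k)$ in $y$ at the initial age. For them $\Delta\lesssim LK^3\theta_k$,
and hence $\kappa\Delta\lesssim L\theta_k$. Now \eqref{life} follows from
Lemma~\ref{rays}(i) and (iii).

Choose $\psi\in C_0^\infty(\R^{n-1})$ whose integer translates sum to one, and
$\varphi_1\in C_0^\infty((0,\infty))$ equal to one on $[\frac18,8]$. The children
$T'$ of $T$ are indexed by their initial slopes. These are the points
$y\in\theta_{k+1}{\mathbb Z}^{n-1}$ within a suitable multiple of $L\theta_k$ of
$y_T(r_k)$. We define
$$\hat f_{T'}(\xi)=\psi\Bigl(\frac{\xi'/\xi_n-y}{\theta_{k+1}}\Bigr)\,
\varphi_1(\xi_n/\la)\,\hat v_T(r_k,\xi).$$
There are $O((LK)^{n-1})$ children, and $\sum f_{T'}-v_T(r_k)$ is negligible.

The kernel of this multiplier decays rapidly on the scale $w_{k+1}$. By
\eqref{life}, $v_T(r_k)$ is concentrated in a ball of radius $O(Lw_k)$. This gives
the first line of \eqref{birth} for $T'$. For the second, note that a function
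$f$ supported in such a ball satisfies
$$\sup_{\xi'}|\hat f(\xi',\xi_n)|^2\lesssim(Lw_k)^{n-1}\int|\hat f(\xi',\xi_n)|^2d\xi'.$$
Up to a negligible error, therefore,
$$\|f_{T'}\|_2^2\lesssim(\la\theta_{k+1}Lw_k)^{n-1}\|f_T\|_2^2
=(L/K)^{n-1}\|f_T\|_2^2 .$$
This completes the construction. The number of nodes is bounded by a power of
$\la$, so sums of negligible errors over the tree are negligible.

\subsection{Counting and error estimates}
For a node $T$ born at time $t$ (that is, at age $t-t_P+r_2$), let
$F_T=S(0,t)f_T$. For the root, $F_T=\Phi_P$.

\begin{lemma}\label{count}
Fix $P$ and $k$, and let $\Sigma$ be a set of nodes of level $k$.
\begin{enumerate}
\item[(a)] For $k\ge4$ and $\rho\ge r_{k-1}$, the balls $B_T(\rho)$, taken over the
nodes $T$ of level $k$ with $h(T^-)\ge\rho$, have overlap $O(K^C)$.
\item[(b)] For $k\ge4$, the number of nodes of level $k$ with $h(T)<h(T^-)$ and
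$h(T)\le\tau$ is $O(K^C\tau\theta_k^{-3})$.
\item[(c)] $\|\sum_{T\in\Sigma}F_T\|_2^2\lesssim K^C\theta_k^{n-1}\,\#\Sigma$.
\item[(d)] If the nodes of $\Sigma$ are active, and $t$ is the time of an age
$\rho\in[r_{k-1},2r_{k+1}]$, then
$$\Bigl\|\sum_{T\in\Sigma}\bigl(S(t,0)F_T-v_T(\rho)\bigr)\Bigr\|_2^2\lesssim K^C\la^{-1}.$$
\end{enumerate}
\end{lemma}

\begin{proof}
(a) For $3\le i\le k-1$, consider the ancestors of level $i$ of these nodes. Let
$n_i$ be the largest number of them with $x_T(\rho)$ in a single ball of radius
$L^2\theta_i\rho$. Then $n_3\le1$. For $i\ge4$, the parents of such a group lie in
a ball of radius $L^2\theta_{i-1}\rho$, by \eqref{close}. Since
$\rho\ge K^2r_{i-1}$, Lemma~\ref{rays}(ii) shows that siblings of level $i$ are
$\gtrsim\theta_i\rho$ apart. Hence $n_i\lesssim L^{2n}n_{i-1}$, and so
$n_{k-1}\lesssim L^{2nm}\le K$. If a given point lies in $B_T$, then $x_{T^-}$ is
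within $O(K^2\theta_{k-1}\rho)$ of it. This leaves $O(K^C)$ possible parents, each
with $O(K^C)$ children.

(b) For each such node equality holds in \eqref{hor}. By (a) and \eqref{l2}, the
sum of $M_T(\rho)^2$ over the nodes with $h(T^-)\ge\rho$ is $O(K^C/\mu_k)$. If
$\nu$ is the number in question, Minkowski's inequality gives
$$\kappa\,\nu^{\frac12}\lesssim K^C\int_0^\tau\rho\,\mu_k^{\frac32}\,d\rho
\lesssim K^C\theta_k^{-\frac32}\tau^{\frac12}.$$

(c) The nodes of $\Sigma$ are born at the same time, and by \eqref{birth} each
$f_T$ is concentrated in $B_T(r_{k-1})$. Now use (a) and the unitarity of $S$.

(d) By \eqref{life}, $v_T$ is concentrated within $O(L/(K\mu_k))$ of $x_T$. The
kernel of $A-A_T$ at $(x,z)$ is bounded by a multiple of
$$\la^{n+1}(1+\la|x-z|)^{-M}\sum_{|\beta|\le M}|a-a_T|_\beta\bigl(\tfrac{x+z}2\bigr)$$
for every $M$. Since $\la/\mu_k\ge K^4$, the function $(A-A_T)v_T$ is concentrated
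in $B_T$. By \eqref{agree} and Schur's test, up to a negligible error,
$$\|(A-A_T)v_T\|_2\lesssim\la\sum_{|\beta|\le n+1}\sup_{B_T}|a-a_{<\mu_k}|_\beta\,\|f_T\|_2 .$$
We sum using (a), \eqref{l2} and \eqref{birth}, and obtain
$$\Bigl\|\sum_{T\in\Sigma}(A-A_T)v_T\Bigr\|_2^2\lesssim K^C\la^2\theta_k^{n-1}\mu_k^{-1}
\lesssim K^C\la^2\theta_k^nr_k .$$
By Duhamel's formula, the quantity in (d) is
$O(K^C\la^2\theta_k^nr_k^3)=O(K^C\la^{-1}\theta_k^{n-6})$. Since $n\ge6$, this
proves (d).
\end{proof}

Taking $\rho=r_k$ in (d), we find that for any set $\Sigma$ of active nodes of one
level
\begin{equation}\label{split}
\Bigl\|\sum_{T\in\Sigma}F_T-\sum_{T':\,T'^-\in\Sigma}F_{T'}\Bigr\|_2^2\lesssim K^C\la^{-1}.
\end{equation}

We now let $P$ vary. Denote by $\Phi^{k,j}_P$ the sum of the $F_T$ over the nodes
of level $k$ and class $j$ in the tree of $P$.

\begin{lemma}\label{step}
If $j\ge k+2$, then
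$$N(\Phi^{k,j},r_{k+1})\lesssim N(\Phi^{k,j},r_k)+K^C(\theta_k^{n-3}+r_k).$$
\end{lemma}

\begin{proof}
We apply Lemma~\ref{nearfar} with $r=r_k$, $r'=r_{k+1}$ and a large constant $C_0$.
Let $J$ precede $J'$, at distance $d\ge C_0r_k$, and let $t^*=\sup J'+r_k$. At
time $t^*$, a point $P$ with $t_P\in J$ has age comparable to $d$ and at most
$2r_{k+1}$. A point $Q$ with $t_Q\in J'$ has age between $r_k$ and $3r_k$.

Take $U=S(t^*,0)$. Let $V_P$ be the sum, at time $t^*$, of the $v_T$ over the
nodes of level $k$ and class $j$ in the tree of $P$. By Lemma~\ref{count}(d) we
may take $\eta=O(K^C\la^{-1/2})$. It remains to show that
\begin{equation}\label{far}
|\langle V_P,V_Q\rangle|\lesssim K^C\theta_k^{n-1}.
\end{equation}

Consider these nodes together with their ancestors. Say that two of them, $T$ in
the tree of $P$ and $\tilde T$ in the tree of $Q$, both of level $i$, are
\emph{matched} if at time $t^*$
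$$|x_T-x_{\tilde T}|\le L^2\theta_id,\qquad|y_T-y_{\tilde T}|\le L^2\theta_i .$$
By \eqref{life}, only matched pairs of level $k$ make a nonnegligible
contribution to \eqref{far}. By \eqref{close}, the parents of a matched pair are
matched.

Take two matched pairs of level $i$ having the same parents. Let $z$ be the
difference of the initial slopes of the two siblings in the tree of $P$, and let
$\tilde z$ be the corresponding difference for $Q$. Comparing slopes at time $t^*$
by Lemma~\ref{rays}(i), we get $|\tilde z|\lesssim|z|+L^2\theta_i$. Comparing
positions by Lemma~\ref{rays}(ii), we get
$$d\,|z|\lesssim r_k|\tilde z|+L^2\theta_id .$$
If $C_0$ is large enough, it follows that $|z|+|\tilde z|\lesssim L^2\theta_i$.
Hence a matched pair has $O(L^{4n})$ matched pairs of children, and there are
$O(L^{4nm})=O(K)$ matched pairs of level $k$. Together with \eqref{birth}, this
gives \eqref{far}.
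\end{proof}

\subsection{End of the proof}
We claim that, for all levels $k$ and classes $j\ge k-1$,
\begin{equation}\label{claim}
N(\Phi^{k,j},r_k)\lesssim K^Cr_j .
\end{equation}
For $k=3$ the only class is $j=m-4$, for which $r_j=K^{-8}$. The claim then
follows from \eqref{triv} and \eqref{birth}.

Assume \eqref{claim} at level $k$, and let $j\ge k$. If $j\ge k+2$, write
$\Phi^{k+1,j}=\Phi^{k,j}+E$. Otherwise put $E=\Phi^{k+1,j}$. Apart from an error
as in \eqref{split}, $E_P$ consists of two sums of functions $F_T$ of level $k+1$.
The first is over the nodes of class $j$ whose parents have larger class. The
second, which is subtracted and occurs only if $j\ge k+2$, is over the nodes of
class less than $j$ whose parents have class $j$.

All of these nodes satisfy $h(T)<h(T^-)$ and $h(T)\le K^2r_j$. By parts (b) and
(c) of Lemma~\ref{count},
$$\|E_P\|_2^2\lesssim K^C\bigl(r_j\theta_{k+1}^{n-4}+\la^{-1}\bigr).$$
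Since $\la r_{k+1}=\theta_{k+1}^{-2}$ and $n\ge6$, \eqref{triv} gives
\begin{equation}\label{E}
N(E,r_{k+1})\lesssim K^C\bigl(r_j\theta_{k+1}^{n-6}+r_{k+1}\bigr)\lesssim K^Cr_j .
\end{equation}

Suppose now that $j\ge k+2$ and that $\Phi^{k,j}$ is not identically zero. Then
\begin{equation}\label{ap}
\theta_k^{n-3}\lesssim K^Cr_j .
\end{equation}
This is obvious if $j=m-4$. If $j<m-4$, some tree contains a node $T$ of level
$i\le k$ with $h(T)<h(T^-)$ and $h(T)\le K^2r_j$. Lemma~\ref{count}(b) then forces
$\theta_i^3\lesssim K^Cr_j$, and $\theta_k^{n-3}\le\theta_i^3$ because $n\ge6$.

From Lemma~\ref{step}, \eqref{E} and \eqref{ap} we conclude that
$$N(\Phi^{k+1,j},r_{k+1})\lesssim N(\Phi^{k,j},r_k)+K^Cr_j\qquad(j\ge k+2).$$
For $j<k+2$ we simply use \eqref{E}. The first term on the right is only
multiplied by a constant, so the power of $K$ does not grow with $k$. This proves
\eqref{claim}.

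Finally, we apply \eqref{split} at each level to expand the root into the leaves
of the tree:
$$\Phi_P=\sum_k\sum_{j=k-1}^{k+1}\Phi_P^{k,j}+E'_P,\qquad\|E'_P\|_2^2\lesssim K^C\la^{-1}.$$
By \eqref{triv}, $N(E',1)\lesssim K^C$. By \eqref{triv} and \eqref{claim}, each of
the other terms satisfies $N(\Phi^{k,j},1)\lesssim r_k^{-1}K^Cr_{k+1}=K^{C+2}$.
This proves \eqref{goal}, and hence Proposition~\ref{prop}. \qed

\section{Proof of the theorems}

\begin{proof}[Proof of Theorem~\ref{thm2}]
For bounded $\la$ Bernstein's inequality suffices, so let $\la$ be large. Put
$w_\la=P_\la w$ and $G(t)=\|\p g(t)\|_\infty$, and let $Y$ be the sum of the two
norms on the right of \eqref{str}. We take the symbol of $P_\la$ to be supported
in $\la/2\le|\xi|\le2\la$. Since $g^{00}$ is constant and
$\|[g,P_\la]\p_x\|_{L^2\to L^2}\lesssim G$, we have
$\|\Box_gw_\la\|_{L^1L^2}\lesssim Y$.

With sums over spatial indices, let
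$$a_\pm=g^{0j}\xi_j\pm\bigl((g^{0j}\xi_j)^2+g^{jk}\xi_j\xi_k\bigr)^{\frac12},$$
so that the symbol of $\Box_g$ is $(\tau-a_+)(\tau-a_-)$. By Moser's estimates,
$\pm a_\pm$ and their negatives satisfy the hypotheses of
Proposition~\ref{prop}, once we extend them outside $[0,T]$ by their values at
spatial infinity. Let $A_\pm$ be the Weyl quantizations of
$a_\pm\varphi_0(|\xi|/\la)$.

We use the following elementary calculus. Consider symbols which are smooth
functions of $g(t,x)$ and $\xi/\la$, supported where $|\xi|\approx\la$. The kernels
of their Weyl and standard quantizations decay rapidly for $|x-z|\gg\la^{-1}$.
Freezing the coefficients at $x$, we see that the two quantizations agree, and
that composition corresponds to multiplication of symbols, up to errors with
$L^2$ operator norm $O(\la^{-1}G)$. These errors are also $O(\la^{-1/2})$
uniformly in $t$, because $H^{\frac{n+1}2}\subset C^{\frac12}$.

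Let $U_\pm=(D_t-A_\mp)w_\la$. The first error bound gives
$$\|(D_t-A_\pm)U_\pm-\Box_gw_\la\|_2\lesssim G\,\|\p w\|_2 .$$
Also $\|U_\pm\|_{L^\infty L^2}\lesssim Y$. By Duhamel's formula and
Proposition~\ref{prop},
\begin{equation}\label{U}
\|\varphi(|D|/\la)U_\pm\|_{L^2L^\infty}\lesssim\la^{\frac{n-1}2+\e}Y,
\qquad\varphi\in C_0^\infty((\tfrac14,4)).
\end{equation}

Take $\varphi=1$ on $[\frac12,2]$, and let $B$ be the standard quantization of
$\varphi(|\xi|/\la)/(a_+-a_-)$. It has norm $O(\la^{-1})$ on $L^\infty$. Since
$U_+-U_-=(A_+-A_-)w_\la$, the second error bound gives
$$\|w_\la-B(U_+-U_-)\|_2\lesssim\la^{-\frac32}\|\p w\|_2 .$$
Apply $\varphi(|D|/\la)$. Use Bernstein's inequality for the error, and \eqref{U}
with a slightly wider cutoff for the main term. The result is
$\la\|w_\la\|_{L^2L^\infty}\lesssim\la^{\frac{n-1}2+\e}Y$. The bound for the time
derivative follows from this, \eqref{U}, and the identity
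$D_tw_\la=\varphi(|D|/\la)(U_++A_-w_\la)$.
\end{proof}

Interpolation with the trivial $L^\infty_tL^2_x$ bound shows that, under the
hypotheses of Theorem~\ref{thm2},
\begin{equation}\label{pq}
\|P_\la\p w\|_{L^p_tL^q_x}\lesssim\la^{\frac{n-1}p+\e}
\bigl(\|\p w\|_{L^\infty L^2}+\|\Box_gw\|_{L^1L^2}\bigr),
\qquad\tfrac1p+\tfrac1q=\tfrac12 .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm1}]
Given Theorem~\ref{thm2}, the argument is a standard one; see \cite{IT} for the
general scheme. Fix $0<\delta<1$ with $2\delta\le s-\tfrac{n+1}2$. Write $\Box_J$
for $g_J^{ij}(u)\p_i\p_j$, and
$E_\sigma(t)=\|u(t)\|_{H^\sigma}+\|\p_tu(t)\|_{H^{\sigma-1}}$.

\emph{A priori bounds.} We use Moser's estimates and the commutator estimate of
Kato-Ponce type
$$\|[\langle D\rangle^{\sigma-1},g]\p_xv\|_2\lesssim
\|\p_xg\|_\infty\|v\|_{H^{\sigma-1}}+\|\p_xg\|_{H^{\sigma-1}}\|v\|_\infty .$$
For $\sigma\ge s$ they show that a solution of \eqref{eq} satisfies
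\begin{equation}\label{comm}
\|\Box_J\langle D\rangle^{\sigma-1}u^J\|_2\le
C_\sigma(\|u\|_\infty)\bigl(\|\p u\|_\infty+\|\p u\|_\infty^2\bigr)E_\sigma .
\end{equation}
Suppose that $u$ is an $H^\infty$ solution on $[0,T]$, $T\le1$, with $E_s(0)\le R$
and $\|\p u\|_{L^2L^\infty}\le1$. Then $\|u\|_\infty\le C(R)$. The energy inequality
and \eqref{comm} give
\begin{equation}\label{energy}
E_\sigma(t)\le C_\sigma(R)E_\sigma(0),\qquad\sigma\ge s .
\end{equation}
In particular the metrics $g_J(u)$ satisfy \eqref{hypg}, with bounds depending
only on $R$. Applying Theorem~\ref{thm2} to $\langle D\rangle^{s-1}u^J$, and also
Bernstein's inequality, we find that
$$\|P_\la\p u\|_{L^2L^\infty}\le C(R)\min\bigl(\la^{-\delta},T^{\frac12}\la^{\frac12}\bigr).$$
The sum over $\la$ is at most $\frac12$ if $T=T(R)$ is small. By continuity in
time and the classical local theory \cite{HKM}, $H^\infty$ data with
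$E_s(0)\le R$ therefore have a solution on $[0,T(R)]$. It satisfies
\eqref{energy} and $\|\p u\|_{L^2L^\infty}\le1$.

\emph{Differences.} Let $u$ and $\tilde u$ be solutions satisfying \eqref{class},
and let $v=u-\tilde u$. Constants may now depend on the norms of $u$ and
$\tilde u$ in \eqref{class}. Since $g_J^{00}$ is constant,
$$\|\Box_Jv^J\|_2\lesssim\|v\,\p_x\p\tilde u\|_2
+(\|\p u\|_\infty+\|\p\tilde u\|_\infty)\|\p v\|_2+\|\p\tilde u\|_\infty^2\|v\|_2 .$$
Define $p$ and $q$ by $\frac{n-1}p=1-\delta$ and $\frac1p+\frac1q=\frac12$. Apply
\eqref{pq} to $\langle D\rangle^{s-1}\tilde u^J$, with $p$ and $q$ interchanged. By
\eqref{comm},
$$\|P_\la\p_x\p\tilde u\|_{L^qL^p}\lesssim\la^{2-s+\frac{n-1}q+\e}\le\la^{-\delta+\e},$$
and so $\|\p_x\p\tilde u\|_{L^qL^p}\lesssim1$.

On an interval $I=[t_0,t_1]$, put
$$Z=\|(v,\p_tv)\|_{L^\infty(I;H^1\times L^2)}+\sum_J\|\Box_Jv^J\|_{L^1(I;L^2)} .$$
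Since $\frac{n-1}p<1$, \eqref{pq} gives $\|v\|_{L^p(I;L^q)}\lesssim Z$. Hence
$\|v\,\p_x\p\tilde u\|_{L^2(I;L^2)}\lesssim Z$. By the energy inequality,
$$Z\lesssim\|(v,\p_tv)(t_0)\|_{H^1\times L^2}
+\bigl(|I|^{\frac12}+\|\p\tilde u\|_{L^2(I;L^\infty)}^2\bigr)Z .$$
We can divide $[0,T]$ into a bounded number of intervals on which the last term
is absorbed. Therefore
\begin{equation}\label{lip}
\|(v,\p_tv)\|_{L^\infty([0,T];H^1\times L^2)}\lesssim\|(v,\p_tv)(0)\|_{H^1\times L^2}.
\end{equation}
This proves uniqueness and the Lipschitz bound.

\emph{Existence and continuity.} For dyadic $\mu$, let $u^\mu$ be the solution
with data $P_{\le\mu}(u_0,u_1)$. Put
$$c_\mu=\sum_\nu\min(\mu/\nu,\nu/\mu)^{\frac12}\,\|P_\nu(u_0,u_1)\|_{H^s\times H^{s-1}},$$
so that $\|c\|_{\ell^2}\lesssim R$. By \eqref{lip}, and \eqref{energy} with
$\sigma=s+1$, the pair $(v,\p_tv)$ for $v=u^{2\mu}-u^\mu$ is $O(\mu^{1-s}c_\mu)$ in
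$H^1\times L^2$ and $O(\mu c_\mu)$ in $H^{s+1}\times H^s$. Its part at frequency
$\la$ is then $O(c_\mu\min((\la/\mu)^{s-1},\mu/\la))$ in $H^s\times H^{s-1}$.

By almost orthogonality, $(u^\mu,\p_tu^\mu)$ converges in
$C([0,T];H^s\times H^{s-1})$, at the rate $(\sum_{\nu\ge\mu}c_\nu^2)^{1/2}$. The
limit solves \eqref{eq} and satisfies $\|\p u\|_{L^2L^\infty}\le1$. The convergence
is uniform on compact sets of data. For fixed $\mu$, the solution $u^\mu$ depends
continuously on the data, by interpolation between \eqref{lip} and
\eqref{energy}. Hence the limit does too.
\end{proof}

\section{Concluding remarks}

The condition $n\ge6$ was used three times: in Lemma~\ref{count}(d), in
\eqref{E}, and in \eqref{ap}. A heuristic computation suggests that it is needed
in Proposition~\ref{prop}. Let $\theta=\la^{-1/5}$. A perturbation of $a$ of size
$\theta^2$, supported on a ball of radius $\theta^4$ which moves with the group
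velocity, has $H^{\frac{n+1}2}$ norm comparable to one. It should trap a normalized
packet of aperture $\theta$ for unit time. The square of the height of that packet
is $\la^n\theta^{n-1}$, which exceeds $\la^{n-1}$ exactly when $n<6$. This
perturbation is not Lipschitz, so it says nothing against Theorem~\ref{thm2} for
$n=4,5$. Such an extension would give \eqref{range} for systems with several
speeds in those dimensions, but we have not proved it.

We also do not know whether \eqref{range} is the true threshold for
well-posedness when $n\ge6$. The scaling exponent is $\frac n2$. The bound
$\p g\in L^1_tL^\infty_x$ plays no role in Proposition~\ref{prop}, and it enters
only through the passage to half-waves and the energy estimates. To go below
$\frac{n+1}2$ one would need, in particular, a substitute for those estimates, of
the kind found in \cite{AIT} for the minimal surface equation.

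\end{document}
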